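\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Schwartz}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}
\allowdisplaybreaks

\begin{document}

\title[On stable energy cascades]{On stable energy cascades for semi-relativistic Schr\"odinger equations}
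\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the transfer of energy to infinite frequency is both stable and generic for two defocusing Hamiltonian equations on the line. The first is the semi-relativistic Schr\"odinger equation with power $1<p<3$. For $\frac12<s<\frac1{p-1}$, an open dense set of localized $H^s$ data produces solutions whose Sobolev norms above the energy space grow at least like a power of $t$, at all large times. The second is the cubic half-wave equation of finite depth. There the same holds for every $s>\frac12$, and for an open dense subset of the Schwartz class. For both equations, we also find open sets of data for which all but an arbitrarily small fraction of the energy cascades. The proof uses no approximate solutions. It rests on a virial identity localized to the light cone, which shows that the front of the wave loses its mass but keeps its momentum.
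\end{abstract}

\maketitle

\section{Introduction}

\noindent
We study the long-time behavior of the defocusing \emph{semi-relativistic Schr\"odinger equation}
\begin{equation}\label{SR}\tag{SR}
 iu_t=\sqrt{1-\partial_x^2}\,u+|u|^{p-1}u,\qquad 1<p<3,
\end{equation}
and of the defocusing \emph{cubic half-wave equation of finite depth}
\begin{equation}\label{FD}\tag{FD}
 iu_t=D\coth(D)\,u+|u|^{2}u .
\end{equation}
Here $u:\R_t\times\R_x\to\C$, $u(0)=u_0$, and $D=-i\partial_x$. We write both equations as $iu_t=\omega(D)u+|u|^{p-1}u$, with $p=3$ in the case of \eqref{FD}.

The equation \eqref{SR} is the massive counterpart of the half-wave equation; see \cite{BGV}. In \eqref{FD}, the operator $|D|$, which is the Dirichlet-to-Neumann map of the half-plane, is replaced by that of a strip. By scaling, our results for \eqref{FD} hold for $D\coth(LD)$ with any depth $L>0$. This operator differs from $|D|$ by a smoothing operator of norm $L^{-1}$.

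Both equations are Hamiltonian and conserve
\begin{equation*}
 M=\int|u|^2\,dx\qtq{and}E=\int\omega(\xi)|\widehat u(\xi)|^2\,d\xi+\tfrac{2}{p+1}\int|u|^{p+1}\,dx .
\end{equation*}
Since $\max(1,|\xi|)\le\omega(\xi)\le1+|\xi|$, every solution is bounded in $H^{1/2}$. Solutions with data in $H^s$, $s>\frac12$, are global; see Proposition~\ref{gwp}. The question is whether their higher Sobolev norms can be unbounded and, if so, whether this behavior is exceptional or typical. We will establish the following strong form of growth.

\begin{definition}[Cascade]\label{cascade}
A solution $u$ \emph{cascades at rate} $\beta>0$ as $t\to+\infty$ if there exists $c>0$ such that
\begin{equation*}
 \int_{|\xi|\ge ct^\beta}|\xi|\,|\widehat u(t,\xi)|^2\,d\xi\ge c\qtq{for all}t\ge1 .
\end{equation*}
Cascades as $t\to-\infty$ are defined in the same way.
\end{definition}

Such a solution satisfies
\begin{equation}\label{growth}
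 \|u(t)\|_{H^\sigma}\gtrsim t^{\beta(\sigma-\frac12)}\qtq{for all}\sigma>\tfrac12\text{ and }t\ge1 .
\end{equation}

\subsection*{Outline of main results}
{\em\begin{enumerate}[(I)]
\item Theorem~\ref{thm/SR}: {\em For \eqref{SR} and $\frac12<s<\frac1{p-1}$, an open dense set of localized $H^s$ data cascades in both time directions.}
\item Theorem~\ref{thm/FD}: {\em For \eqref{FD}, the same is true for every $s>\frac12$ and in the Schwartz class.}
\item Theorem~\ref{thm/complete}: {\em For both equations and every $s>\frac12$, there is a nonempty open set of data for which nearly all of the energy cascades.}
\end{enumerate}}

\subsection{Generic cascades}
For $k>0$, let $H^{s,k}$ be the space with norm $\|f\|_{H^s}+\|\langle x\rangle^kf\|_{L^2}$, and set
\begin{equation*}
 \beta_k=\frac{2}{p+1}\cdot\frac{k}{k+1}.
\end{equation*}

\begin{theorem}\label{thm/SR}
Let $1<p<3$, $\frac12<s<\frac1{p-1}$, and $k>\frac{p-1}{3-p}$. There is an open dense set $\cU\subset H^{s,k}$ such that every solution of \eqref{SR} with $u_0\in\cU$ cascades at rate $\beta_k$ as $t\to\pm\infty$.
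\end{theorem}

In particular, $\cU$ contains arbitrarily small data. When $1<p<2$, we may take $s=k=1$. Thus an open dense set of $H^1$ data of finite variance yields global $H^1$ solutions with $\|u(t)\|_{H^1}\gtrsim|t|^{\frac1{2(p+1)}}$.

The restriction on $s$ reflects the dispersion that \eqref{SR} retains at high frequency. For \eqref{FD} this dispersion is exponentially weak, and the restriction disappears.

\begin{theorem}\label{thm/FD}
Let $s>\frac12$ and $k>0$. There is an open dense set $\cU\subset H^{s,k}$ such that every solution of \eqref{FD} with $u_0\in\cU$ cascades at rate $\beta_k=\frac{k}{2(k+1)}$ as $t\to\pm\infty$.

Moreover, there is an open dense subset of $\Schwartz(\R)$ for which the solution cascades at every rate $\beta<\frac12$ as $t\to\pm\infty$.
\end{theorem}

\subsection{A virial identity on the light cone}
Our starting point is an idea that Kowalski \cite{Kowalski} used to prove norm inflation for the Gabitov--Turitsyn equation, where no approximate solution is available. In that work, the virial identity forces $\Im\int\overline u\,x\cdot\nabla u$ to become large while the variance stays small. The Cauchy--Schwarz inequality then forces $\|\nabla u\|_{L^2}$ to be large.

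We compare a weighted momentum with a weighted mass in the same way, but over infinite time and with weights that travel at the speed of light. Mass cannot move faster than light, so it drains out of the region ahead of a light ray. Momentum, on the other hand, is pushed into this region by the pressure of the defocusing nonlinearity. A fixed amount of momentum carried by a vanishing amount of mass must move to infinite frequency.

To make this precise, let
\begin{equation*}
 \phi(x)=\frac1{1+e^{-x}}\qtq{and}\chi(x)=\sqrt{\phi'(x)}=\tfrac12\sech(\tfrac x2).
\end{equation*}
We measure the mass and the momentum ahead of the ray $x=t+y$ by
\begin{equation*}
 M_y(t)=\int\phi(x-t-y)|u|^2\,dx\qtq{and}P_y(t)=\Im\int\phi(x-t-y)\,\overline u\,u_x\,dx ,
\end{equation*}
and we let $g_y(t,x)=\chi(x-t-y)u(t,x)$ be the part of the solution near that ray. Finally, set
\begin{equation*}
 h(z)=\omega(z)-z\qtq{and}\nu(\xi)=-2\Im h(\xi+\tfrac i2).
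\end{equation*}
The function $\nu$ is positive and bounded; see Lemma~\ref{symbol}. It plays the role of $1-\omega'(\xi)$, the speed at which frequency $\xi$ falls behind the light ray.

\begin{proposition}[Virial identity]\label{virial}
Let $u$ solve \eqref{SR} or \eqref{FD} with $u_0\in H^s$, $s>\frac12$. Then $M_y$ and $P_y$ are $C^1$ in time. Writing $F_y=\int\nu(\xi)|\widehat{g_y}(\xi)|^2\,d\xi$, we have
\begin{align}
 \dot M_y&=-F_y,\label{virial/M}\\
 \dot P_y&=\tfrac{p-1}{p+1}\int\phi'(x-t-y)|u|^{p+1}\,dx-\int\xi\,\nu(\xi)|\widehat{g_y}(\xi)|^2\,d\xi+O(F_y),\label{virial/P}
\end{align}
where the implicit constant is absolute.
\end{proposition}

The second term in \eqref{virial/P} is the momentum carried away by the escaping mass. Our main task is to bound the total loss, over all time, in terms of the initial mass near and ahead of the ray.

Let $q=\frac{p-1}2$. We call a pair $(k,\gamma)$ \emph{admissible} if
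\begin{equation*}
 k>0,\qquad q\big(1+\tfrac1k\big)<\gamma,\qtq{and}
 \begin{cases}\gamma=1&\text{for \eqref{SR}},\\ \gamma\ge1&\text{for \eqref{FD}}.\end{cases}
\end{equation*}
For \eqref{SR}, this is the condition $k>\frac{p-1}{3-p}$. For \eqref{FD}, any $k>0$ is allowed once $\gamma$ is large. We introduce the weights
\begin{equation*}
 \Psi(x)=\int_0^\infty\frac{\phi(x-y)}{(1+y)^2}\,dy\qtq{and}\Theta_k(x)=\int_0^\infty\phi'(x-y)(1+y)^{2k}\,dy ,
\end{equation*}
and, for $a\in\R$, the functionals
\begin{equation*}
 \cP_a(f)=\Im\int\Psi(x-a)\,\overline f\,f'\,dx\qtq{and}\cB_a(f)=\int\Theta_k(x-a)|f|^2\,dx .
\end{equation*}

\begin{proposition}[Cascade criterion]\label{criterion}
For each admissible $(k,\gamma)$ there is a constant $C_*=C_*(p,k,\gamma)$ with the following property. Let $u_0\in H^{s,\ell}$ with $s>\frac12$ and $\ell\ge k$. Suppose that for some $a\in\R$,
\begin{equation}\label{condition}
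 \Gamma_a(u_0):=\cP_a(u_0)-C_*\Big[\cB_a(u_0)+\cB_a(u_0)^{1-\frac q\gamma}\Big]>0 .
\end{equation}
Then for each $0<\Gamma<\Gamma_a(u_0)$ there exists $c>0$ such that
\begin{equation}\label{conclusion}
 \int_{|\xi|\ge ct^{\beta_\ell}}|\xi|\,|\widehat u(t,\xi)|^2\,d\xi\ge\frac{\Gamma^2}{\big(\sqrt E+\sqrt M\big)^2}\qtq{for all}t\ge1 .
\end{equation}
\end{proposition}

Condition \eqref{condition} is open. It can be arranged by placing a tiny high-frequency bump ahead of any compactly supported function, which leads to Theorems~\ref{thm/SR} and~\ref{thm/FD}. Applied to a single large bump, it gives our last result.

\begin{theorem}\label{thm/complete}
Consider \eqref{SR} with $k>\frac{p-1}{3-p}$, or \eqref{FD} with $k>0$. Let $s>\frac12$ and $0<\eps<1$. There is a nonempty open subset of $H^{s,k}$ such that each solution with data in this set satisfies, for some $c>0$,
\begin{equation*}
 \int_{|\xi|\ge ct^{\beta_k}}|\xi|\,|\widehat u(t,\xi)|^2\,d\xi\ge(1-\eps)E\qtq{for all}t\ge1 .
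\end{equation*}
\end{theorem}

\subsection{Connection to weak turbulence}
Bourgain \cite{Bourgain00} asked whether the defocusing cubic NLS on $\T^2$ has orbits that are unbounded in a high Sobolev norm. He had earlier constructed such orbits for a wave equation with a spectrally modified Laplacian \cite{Bourgain96}. Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} obtained arbitrarily large finite growth on $\T^2$, and they pointed to the further question of whether unbounded growth is generic. Unbounded orbits were then found on $\R\times\T^d$, $d\ge2$, by Hani, Pausader, Tzvetkov, and Visciglia \cite{HPTV}.

For the cubic half-wave equation on the line, finite growth was shown by Pocovnicu \cite{Pocovnicu} and, in the focusing case, by G\'erard, Lenzmann, Pocovnicu, and Rapha\"el \cite{GLPR}. Very recently, Chen constructed infinite cascades for the cubic half-wave equation on the line \cite{Chen-line} and on the torus \cite{Chen-torus}, and for the cubic NLS on $\T^2$ \cite{Chen-NLS}.

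Genericity is known for the completely integrable cubic Szeg\H{o} equation, by work of G\'erard and Grellier \cite{GG} on the circle and of G\'erard and Pushnitski \cite{GP} on the line. Those theorems give growth along a sequence of times for a dense $G_\delta$ set of data. Open sets of cascading data were obtained by G\'erard and Grellier \cite{GG-damped} after adding a damping term, which destroys the Hamiltonian structure.

Theorems~\ref{thm/SR} and~\ref{thm/FD} answer the genericity question for two Hamiltonian equations, with no appeal to integrability. The set of data is open as well as dense, and the growth \eqref{growth} holds at every large time. To our knowledge, an open set of cascading data was not previously known for an undamped equation of half-wave type, and no unbounded orbit was known for \eqref{SR}. Our results do not cover the half-wave equation itself or the endpoint $p=3$ of \eqref{SR}; see Section~\ref{remark}.

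Besides \cite{Kowalski}, we draw on several earlier ideas. The closest mechanism is that of \cite{GG-damped}, where the damping removes mass and preserves momentum. Here, radiation away from the light cone takes the place of damping. Tao \cite{Tao} exploited the different speeds of two conserved densities for the generalized KdV equation, and moving monotone weights are central to the work of Martel and Merle \cite{MM}. The exact identity \eqref{virial/M} is an instance of the positive commutators of Howland \cite{Howland} and Kato \cite{Kato}. Maximal velocity bounds based on analytic continuation of the symbol appear in \cite{SW}.

\subsection*{Notation}
We write $A\lesssim B$ when $A\le CB$ for some constant $C$, and $A\sim B$ when $A\lesssim B\lesssim A$. We set $\xi_+=\max(\xi,0)$ and $\langle x\rangle=(1+x^2)^{1/2}$, and we abbreviate the nonlinearity as $\cN(f)=|f|^{p-1}f$.

The Fourier transform is $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$. By $f_{\le N}$ and $f_{>N}$ we denote the sharp projections of $f$ onto $|\xi|\le N$ and $|\xi|>N$. The pairing $\langle f,g\rangle=\int\overline f\,g$ also denotes the duality between $H^{1/2}$ and $H^{-1/2}$. Integrals such as $P_y$ and $\cP_a$ are understood in this sense.

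\section{Preliminaries and linear theory}

We first recall the standard well-posedness theory.

\begin{proposition}\label{gwp}
Let $\frac12<s\le1$ for \eqref{SR}, or $s>\frac12$ for \eqref{FD}. For each $u_0\in H^s$ there is a unique global solution $u\in C(\R;H^s)$. It conserves $M$ and $E$, and $\cN(u)\in C(\R;H^{1/2})$.
\end{proposition}

\begin{proof}
In the stated range of $s$,
\begin{equation*}
 \|\cN(f)\|_{H^s}\lesssim\|f\|_{L^\infty}^{p-1}\|f\|_{H^s}\qtq{and}
 \|\cN(f)-\cN(g)\|_{L^2}\lesssim\big(\|f\|_{L^\infty}+\|g\|_{L^\infty}\big)^{p-1}\|f-g\|_{L^2}.
\end{equation*}
As $H^s\subset L^\infty$, the Duhamel map is a contraction for short times on a ball of $L^\infty_tH^s_x$ with the $L^\infty_tL^2_x$ metric. This gives a unique local solution in $C_tH^s_x$.

Interpolating the two estimates shows that $\cN:H^s\to H^{1/2}$ is continuous. The conservation laws then follow by differentiating the mass and energy of $u_{\le N}$ and letting $N\to\infty$. Since $p\le3$ and $u$ is bounded in $H^{1/2}$, the Brezis--Gallouet inequality \cite{BG} gives
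\begin{equation*}
 \|u\|_{L^\infty}^{p-1}\lesssim_{E,s}\log\big(e+\|u\|_{H^s}\big).
\end{equation*}
By Gronwall's inequality, $\|u(t)\|_{H^s}$ is finite for all time.
\end{proof}

For \eqref{SR} with $s>1$, we regard $u$ as the global $H^1$ solution. Bounds such as \eqref{growth} remain meaningful even if a higher norm is infinite.

For both equations, $h$ is holomorphic near the strip $|\Im z|\le\frac12$, grows at most linearly there, and is real on $\R$.

\begin{lemma}\label{symbol}
We have $\nu(\xi)\sim n(\xi)$ on $\R$, where
\begin{equation*}
 n(\xi)=(1+\xi_+)^{-2}\ \text{ for \eqref{SR}}\qtq{and}n(\xi)=(1+\xi_+)e^{-2\xi_+}\ \text{ for \eqref{FD}}.
\end{equation*}
Consequently, if $\gamma=1$ for \eqref{SR} or $\gamma\ge1$ for \eqref{FD}, then
\begin{equation}\label{split}
 \xi\,\nu(\xi)\le N\nu(\xi)+C_\gamma N^{-\gamma}\qtq{for all}\xi\in\R\text{ and }N\ge1 .
\end{equation}
\end{lemma}

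\begin{proof}
For \eqref{SR}, write $\xi+\frac i2=\sinh(\alpha+i\theta)$ with $|\theta|<\frac\pi2$. Then $h(\xi+\frac i2)=e^{-\alpha-i\theta}$, while
\begin{equation*}
 \cosh\alpha\,\sin\theta=\tfrac12\qtq{and}\xi=\sinh\alpha\,\cos\theta .
\end{equation*}
Thus $0<\theta\le\frac\pi6$, so $\xi$ and $\sinh\alpha$ have the same sign and comparable size. It follows that
\begin{equation*}
 \nu(\xi)=2e^{-\alpha}\sin\theta=\frac2{1+e^{2\alpha}}\sim(1+\xi_+)^{-2}.
\end{equation*}

For \eqref{FD}, we have $h(z)=2z/(e^{2z}-1)$. With $r=2\xi$, this gives
\begin{equation*}
 \nu(\xi)=2\,\frac{1+e^r(r\sin1-\cos1)}{|e^{r+i}-1|^2}.
\end{equation*}
The function $e^r(r\sin1-\cos1)$ attains its minimum at $r_0=\cot1-1<0$, with value $-e^{r_0}\sin1>-1$. Hence $\nu$ is continuous and positive. Moreover, $\nu\to2$ as $\xi\to-\infty$, and $\nu\sim\xi e^{-2\xi}$ as $\xi\to+\infty$.

To prove \eqref{split}, use $\nu\ge0$ when $\xi\le N$ and $\nu(\xi)\lesssim_\gamma\xi^{-1-\gamma}$ when $\xi>N$.
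\end{proof}

We will use the classical integrals
\begin{equation*}
 \int e^{-ix\zeta}\chi(x)\,dx=\pi\sech(\pi\zeta)\qtq{and}\int e^{-ix\zeta}\phi'(x)\,dx=\frac{\pi\zeta}{\sinh(\pi\zeta)}.
\end{equation*}
They show that, on the Fourier side, multiplication by $\chi$ and by $\phi$ have the kernels
\begin{equation}\label{kernels}
 \tfrac12\sech\pi(\xi-\eta)\qtq{and}\tfrac12\delta(\xi-\eta)+\operatorname{p.v.}\frac1{2i\sinh\pi(\xi-\eta)},
\end{equation}
respectively. The next identity is a case of the construction in \cite{Kato}, and we include a short proof.

\begin{lemma}[Commutator identity]\label{commutator}
As operators on $H^1$, we have $i[h(D),\phi]=-\chi\,\nu(D)\,\chi$.
\end{lemma}

\begin{proof}
Fix real numbers $\xi\ne\eta$ and integrate
\begin{equation*}
 \frac{h(z)}{\sinh\pi(z-\xi)\,\sinh\pi(z-\eta)}
\end{equation*}
counterclockwise around the strip $|\Im z|\le\frac12$. The integrand decays exponentially, and its only poles in the strip are $\xi$ and $\eta$. On the lines $z=\lambda\pm\frac i2$, the denominator equals $-\cosh\pi(\lambda-\xi)\cosh\pi(\lambda-\eta)$. Also, $h(\lambda+\frac i2)-h(\lambda-\frac i2)=-i\nu(\lambda)$. The residue theorem therefore gives
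\begin{equation*}
 \frac{h(\xi)-h(\eta)}{2\sinh\pi(\xi-\eta)}=-\frac14\int\sech\pi(\xi-\lambda)\,\nu(\lambda)\,\sech\pi(\lambda-\eta)\,d\lambda .
\end{equation*}
By \eqref{kernels}, the two sides are the kernels of $i[h(D),\phi]$ and $-\chi\nu(D)\chi$. This proves the identity on $\Schwartz(\R)$, and it extends to $H^1$ by density.
\end{proof}

We close this section with two multiplier bounds.

\begin{lemma}\label{multipliers}
\emph{(i)} Let $\tau(x)=\tanh(\frac x2)$. For all $g\in L^2$,
\begin{equation*}
 \|\nu(D)^{1/2}(\tau g)\|_{L^2}\lesssim\|\nu(D)^{1/2}g\|_{L^2}.
\end{equation*}
\emph{(ii)} If $0\le\psi\le1$ and $|\psi'|\le1$, then $\|\psi f\|_{\dot H^{1/2}}\le\|f\|_{\dot H^{1/2}}+\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
In (i), we may replace $\nu$ by $n$. In both cases of Lemma~\ref{symbol}, $n$ is bounded and $\log\sqrt n$ is $1$-Lipschitz. Since $\tau=2\phi-1$, \eqref{kernels} shows that the kernel of $[n(D)^{1/2},\tau]$ is bounded in modulus by
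\begin{equation*}
 \frac{\big|\sqrt{n(\xi)}-\sqrt{n(\eta)}\big|}{\sinh\pi|\xi-\eta|}\le\frac{e^{|\xi-\eta|}-1}{\sinh\pi|\xi-\eta|}\,\sqrt{n(\eta)} .
\end{equation*}
The first factor on the right is an integrable function of $\xi-\eta$. Young's inequality and the bound $|\tau|\le1$ now give (i).

For (ii), recall that $\|f\|_{\dot H^{1/2}}^2=\frac1{2\pi}\iint\frac{|f(x)-f(y)|^2}{|x-y|^2}\,dx\,dy$. We have
\begin{equation*}
 |(\psi f)(x)-(\psi f)(y)|\le|f(x)-f(y)|+\min(1,|x-y|)\,|f(y)| .
\end{equation*}
The claim follows from Minkowski's inequality, since $\int\min(1,z^2)z^{-2}\,dz=4<2\pi$.
\end{proof}

\section{Virial identity}

In this section, we prove Proposition~\ref{virial}.

\begin{proof}
We may assume $\frac12<s\le1$. Let $w(t,x)=u(t,x+t+y)$, so that
\begin{equation*}
 iw_t=h(D)w+\cN(w).
\end{equation*}
Set $g=\chi w$. This is a translate of $g_y$, so $|\widehat g|=|\widehat{g_y}|$. We have $M_y=\langle w,A_0w\rangle$ and $P_y=\langle w,A_1w\rangle$, where
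\begin{equation*}
 A_0=\phi\qtq{and}A_1=\tfrac12(\phi D+D\phi)=-i\big(\phi\,\partial_x+\tfrac12\phi'\big).
\end{equation*}
By Lemma~\ref{commutator},
\begin{equation*}
 i[h(D),A_0]=-\chi\nu(D)\chi\qtq{and}i[h(D),A_1]=-\tfrac12\big(\chi\nu(D)\chi D+D\chi\nu(D)\chi\big).
\end{equation*}
As $\nu$ is bounded, both $A_j$ and both commutators are bounded from $H^{1/2}$ to $H^{-1/2}$. Moreover, $w$ and $\cN(w)$ belong to $C_tH_x^{1/2}$. We may therefore differentiate $\langle w_{\le N},A_jw_{\le N}\rangle$, integrate in time, and let $N\to\infty$. This shows that $\langle w,A_jw\rangle$ is $C^1$, with
\begin{equation}\label{heisenberg}
 \frac d{dt}\langle w,A_jw\rangle=\big\langle w,i[h(D),A_j]w\big\rangle+2\Re\big\langle-i\cN(w),A_jw\big\rangle .
\end{equation}

For $j=0$, the last term vanishes and we obtain \eqref{virial/M}.

For $j=1$, we first treat the nonlinear term. If $w$ is a Schwartz function, integration by parts gives
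\begin{align*}
 2\Re\big\langle-i\cN(w),A_1w\big\rangle
 &=\tfrac2{p+1}\int\phi\,\partial_x|w|^{p+1}\,dx+\int\phi'|w|^{p+1}\,dx\\
 &=\tfrac{p-1}{p+1}\int\phi'|w|^{p+1}\,dx .
\end{align*}
The first and last expressions are continuous on $H^s$, so they agree for all $w\in H^s$.

For the linear term, $\chi'=-\frac12\tau\chi$ implies $\chi Dw=Dg-\frac i2\tau g$. Hence
\begin{align*}
 \big\langle w,i[h(D),A_1]w\big\rangle
 &=-\Re\big\langle\nu(D)g,\chi Dw\big\rangle\\
 &=-\int\xi\,\nu(\xi)|\widehat g(\xi)|^2\,d\xi+\tfrac12\Re\big\langle\nu(D)g,i\tau g\big\rangle .
\end{align*}
By Cauchy--Schwarz and Lemma~\ref{multipliers}(i), the last term is $O(F_y)$. Inserting both computations into \eqref{heisenberg} proves \eqref{virial/P}.
\end{proof}

\section{Transfer of energy to high frequencies}

In this section, we prove Proposition~\ref{criterion}. By translation invariance, we may take $a=0$. Throughout, $(k,\gamma)$ is admissible, $u_0\in H^{s,k}$ is nonzero, and $t\ge0$.

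We write $m_y(t)=\|g_y(t)\|_{L^2}^2$ for the mass near the ray $x=t+y$. Since $\phi(x-y)=\int_y^\infty\phi'(x-y')\,dy'$, we have
\begin{equation}\label{primitive}
 M_y(t)=\int_y^\infty m_{y'}(t)\,dy' .
\end{equation}
We average over rays using the probability measure $(1+y)^{-2}dy$ on $[0,\infty)$. Set
\begin{equation*}
 \mathbf M(t)=\int_0^\infty\frac{M_y(t)}{(1+y)^2}\,dy,
\end{equation*}
and define $\mathbf P$, $\mathbf m$, and $\mathbf F$ from $P_y$, $m_y$, and $F_y$ in the same way. Then
\begin{equation}\label{averaged}
 \mathbf P(t)=\Re\big\langle\Psi(\cdot-t)u,Du\big\rangle\qtq{and}\int\Psi(x-t)|u|^2\,dx=\mathbf M(t)\le M_0(t).
\end{equation}
In particular, $\mathbf P(0)=\cP_0(u_0)$. As $0\le\Psi\le1$ and $|\Psi'|\le1$, Lemma~\ref{multipliers}(ii) yields
\begin{equation}\label{Pbound}
 |\mathbf P(t)|\le\big(\sqrt E+\sqrt M\big)\sqrt E .
\end{equation}

All terms in \eqref{virial/M} and \eqref{virial/P} are bounded uniformly in $t$ and $y$, so these identities may be averaged. For instance, $\dot{\mathbf M}=-\mathbf F$. Note also that $\mathbf M$ and $\mathbf m$ never vanish, because the weights are positive and $u(t)\ne0$.

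\subsection{A monotonicity formula}
The pressure term in \eqref{virial/P} only sees the mass near a ray. Our first lemma shows that this mass controls all of the mass ahead of the ray.

\begin{lemma}\label{confinement}
If $u_0\in H^{s,\ell}$ with $\ell>0$, then for all $t\ge0$,
\begin{equation*}
 M_0(t)^{1+\frac1\ell}\le B_\ell^{\frac1\ell}\,\mathbf m(t),\qtq{where}B_\ell=\int\Theta_\ell|u_0|^2\,dx<\infty .
\end{equation*}
Moreover, $M_0(0)\le B_\ell$.
\end{lemma}

\begin{proof}
We have $\Theta_\ell(x)\lesssim_\ell\langle x\rangle^{2\ell}$, so $B_\ell$ is finite. By \eqref{primitive} and Tonelli's theorem,
\begin{equation*}
 \int_0^\infty m_y(t)(1+y)^{2\ell}\,dy=M_0(t)+2\ell\int_0^\infty M_y(t)(1+y)^{2\ell-1}\,dy .
\end{equation*}
At $t=0$, the left side equals $B_\ell$, which gives the last claim. By \eqref{virial/M}, the right side is nonincreasing in $t$. H\"older's inequality now gives
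\begin{equation*}
 M_0(t)=\int_0^\infty m_y\,dy
 \le\bigg(\int_0^\infty\frac{m_y\,dy}{(1+y)^2}\bigg)^{\frac\ell{\ell+1}}\bigg(\int_0^\infty m_y(1+y)^{2\ell}\,dy\bigg)^{\frac1{\ell+1}}
 \le\mathbf m^{\frac\ell{\ell+1}}B_\ell^{\frac1{\ell+1}}.\qedhere
\end{equation*}
\end{proof}

We can now bound the total loss of momentum.

\begin{lemma}\label{monotonicity}
Let $B=\cB_0(u_0)$ and $c_p=\frac{p-1}{p+1}$. There exists $C_*=C_*(p,k,\gamma)$ such that for all $t\ge0$,
\begin{equation*}
 \mathbf P(t)\ge\mathbf P(0)-C_*\big[B+B^{1-\frac q\gamma}\big]+\frac{c_p}2\int_0^t\mathbf m(t')^{1+q}\,dt' .
\end{equation*}
\end{lemma}

\begin{proof}
Since $\int\phi'=1$ and $p+1=2(1+q)$, Jensen's inequality gives
\begin{equation*}
 \int\phi'(x-t-y)|u|^{p+1}\,dx\ge m_y^{1+q}.
\end{equation*}
Combining \eqref{virial/P} with \eqref{split}, we find that for every $N\ge1$,
\begin{equation*}
 \dot P_y\ge c_p\,m_y^{1+q}-C_\gamma N^{-\gamma}m_y-CNF_y .
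\end{equation*}
Averaging in $y$ and using Jensen's inequality again, we obtain
\begin{equation*}
 \dot{\mathbf P}\ge c_p\,\mathbf m^{1+q}-C_\gamma N^{-\gamma}\mathbf m-CN\mathbf F .
\end{equation*}
At each time, we choose
\begin{equation*}
 N=1+\big(2C_\gamma/c_p\big)^{\frac1\gamma}\,\mathbf m^{-\frac q\gamma}.
\end{equation*}
With this choice, half of the pressure term absorbs the second term. Thus
\begin{equation}\label{ode}
 \dot{\mathbf P}\ge\tfrac{c_p}2\,\mathbf m^{1+q}-C'\big(1+\mathbf m^{-\frac q\gamma}\big)\mathbf F,
\end{equation}
where $C'$ depends only on $p$ and $\gamma$.

Let $\vartheta=\frac q\gamma(1+\frac1k)$. Admissibility means precisely that $\vartheta<1$. Lemma~\ref{confinement} with $\ell=k$, together with $\mathbf M\le M_0$, gives
\begin{equation*}
 \mathbf m^{-\frac q\gamma}\le B^{\frac q{k\gamma}}\,\mathbf M^{-\vartheta}\qtq{and}\mathbf M(0)\le B .
\end{equation*}
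Since $\mathbf F=-\dot{\mathbf M}\ge0$, it follows that
\begin{equation}\label{loss}
 \int_0^t\big(1+\mathbf m^{-\frac q\gamma}\big)\mathbf F\,dt'
 \le\int_0^{B}\big(1+B^{\frac q{k\gamma}}\mu^{-\vartheta}\big)\,d\mu
 =B+\frac{B^{1-\frac q\gamma}}{1-\vartheta}.
\end{equation}
Integrating \eqref{ode} proves the lemma with $C_*=C'/(1-\vartheta)$.
\end{proof}

\subsection{Proof of Proposition~\ref{criterion}}

\begin{proof}
We take $C_*$ from Lemma~\ref{monotonicity} and write $\Gamma_0=\Gamma_0(u_0)>0$. That lemma and \eqref{Pbound} imply
\begin{equation}\label{two}
 \mathbf P(t)\ge\Gamma_0\ \text{ for all }t\ge0\qtq{and}\int_0^\infty\mathbf m(t)^{1+q}\,dt<\infty .
\end{equation}

We first show that the mass ahead of the light ray decays. Note that $(1+q)(1+\frac1\ell)=1/\beta_\ell$. Since $M_0$ is nonincreasing, Lemma~\ref{confinement} gives
\begin{equation*}
 t\,M_0(t)^{1/\beta_\ell}\le\int_0^tM_0(t')^{1/\beta_\ell}\,dt'\le B_\ell^{\frac{1+q}\ell}\int_0^\infty\mathbf m(t')^{1+q}\,dt' .
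\end{equation*}
Hence there is a constant $K$, depending on the solution, such that $M_0(t)\le Kt^{-\beta_\ell}$ for all $t>0$. Let $v=\Psi(\cdot-t)u(t)$. Since $\Psi^2\le\Psi$, \eqref{averaged} and Lemma~\ref{multipliers}(ii) show that
\begin{equation*}
 \|v\|_{L^2}^2\le Kt^{-\beta_\ell}\qtq{and}\|v\|_{\dot H^{1/2}}\le\sqrt E+\sqrt M .
\end{equation*}

We now compare this with the lower bound on the momentum. For any $N>0$, \eqref{averaged} and \eqref{two} give
\begin{align*}
 \Gamma_0&\le\big|\langle v,Du_{\le N}\rangle\big|+\big|\langle v,Du_{>N}\rangle\big|\\
 &\le\big(Kt^{-\beta_\ell}NE\big)^{1/2}+\big(\sqrt E+\sqrt M\big)\|u_{>N}(t)\|_{\dot H^{1/2}} .
\end{align*}
Choose $N=ct^{\beta_\ell}$ with $c=(\Gamma_0-\Gamma)^2/(KE)$. The first term on the right then equals $\Gamma_0-\Gamma$, and \eqref{conclusion} follows.
\end{proof}

\section{Stability and genericity}

In this section, we prove Theorems~\ref{thm/SR}, \ref{thm/FD}, and~\ref{thm/complete}. For admissible $(k,\gamma)$ and $s>\frac12$, let
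\begin{equation*}
 \cU_+(k,\gamma)=\big\{f\in H^{s,k}:\Gamma_a(f)>0\text{ for some }a\in\R\big\}.
\end{equation*}
Each $\cP_a$ is continuous on $H^{1/2}$ by Lemma~\ref{multipliers}(ii), and each $\cB_a$ is continuous on $H^{0,k}$. Therefore $\cU_+(k,\gamma)$ is open in $H^{s,k}$.

Throughout, we fix a real-valued $b\in C_c^\infty((0,1))$ with $\|b\|_{L^2}=1$.

\subsection{Approximation by cascading data}

\begin{lemma}\label{density}
Let $(k,\gamma)$ be admissible and $f\in C_c^\infty(\R)$. There are functions $f_\delta\in C_c^\infty\cap\cU_+(k,\gamma)$ such that $f_\delta\to f$ in $H^{\sigma,\ell}$ as $\delta\to0$, for all $\ell>0$ and all $0\le\sigma<\frac\gamma{p-1}$.
\end{lemma}

\begin{proof}
Suppose that $f$ is supported in $[-R,R]$. For $0<\delta<1$ and a constant $K\ge1$ to be chosen, set
\begin{equation*}
 f_\delta(x)=f(x)+\delta e^{iNx}b(x-a),\qquad a=R+2\log\tfrac1\delta,\qquad N=K\delta^{-\frac{2q}\gamma}.
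\end{equation*}
The two summands have disjoint supports.

Both $\phi(x)$ and $\phi'(x)$ are at most $e^x$, so $\Psi(x)+\Theta_k(x)\lesssim_ke^x$. On the support of $f$, the weights $\Psi(x-a)$ and $\Theta_k(x-a)$ are therefore $O(\delta^2)$. On the support of the bump, we have $\Psi(x-a)\ge\Psi(0)>0$ and $\Theta_k(x-a)\lesssim_k1$. Hence
\begin{equation*}
 \cP_a(f_\delta)\ge\Psi(0)\,\delta^2N-C_f\,\delta^2\qtq{and}\cB_a(f_\delta)\le C_f\,\delta^2,
\end{equation*}
where $C_f$ is independent of $\delta$ and $K$. It follows that
\begin{equation*}
 \Gamma_a(f_\delta)\ge\big(\Psi(0)K-C_f'\big)\,\delta^{2-\frac{2q}\gamma},
\end{equation*}
with $C_f'$ also independent of $\delta$ and $K$. We fix $K$ so large that the right side is positive.

Finally, since $2q=p-1$,
\begin{equation*}
 \|f_\delta-f\|_{H^{\sigma,\ell}}\lesssim\delta N^\sigma+\delta\langle a\rangle^\ell
 =K^\sigma\delta^{1-\frac{\sigma(p-1)}\gamma}+\delta\langle a\rangle^\ell .
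\end{equation*}
This tends to zero as $\delta\to0$ whenever $\sigma<\frac\gamma{p-1}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm/SR} and~\ref{thm/FD}}

\begin{proof}
For \eqref{SR}, take $\gamma=1$. For \eqref{FD}, take any $\gamma>\max(2s,1+\frac1k)$. In either case, $(k,\gamma)$ is admissible and $s<\frac\gamma{p-1}$.

Since $C_c^\infty$ is dense in $H^{s,k}$, Lemma~\ref{density} shows that the open set $\cU_+=\cU_+(k,\gamma)$ is dense. By Proposition~\ref{criterion} with $\ell=k$, every solution with data in $\cU_+$ cascades at rate $\beta_k$ as $t\to+\infty$.

Because $\omega$ is real and even, $\overline{u(-t,x)}$ is a solution whenever $u$ is. Complex conjugation is also an isometry of $H^{s,k}$. Therefore
\begin{equation*}
 \cU=\big\{f\in\cU_+:\overline f\in\cU_+\big\}
\end{equation*}
is the intersection of two open dense sets, and its elements cascade in both time directions. This proves Theorem~\ref{thm/SR} and the first part of Theorem~\ref{thm/FD}.

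For the second part, consider \eqref{FD} and let
\begin{equation*}
 \mathcal V_+=\Schwartz(\R)\cap\bigcup_{\gamma\ge3}\cU_+(1,\gamma).
\end{equation*}
This set is open in $\Schwartz(\R)$. The norms of $H^{\sigma,\ell}$ generate the Schwartz topology, and $C_c^\infty$ is dense in it. Given $\sigma$ and $\ell$, we may apply Lemma~\ref{density} with $\gamma>\max(3,2\sigma)$. This shows that $\mathcal V_+$ is dense.

For $u_0\in\mathcal V_+$, Proposition~\ref{criterion} applies with every $\ell\ge1$, and $\beta_\ell\to\frac12$ as $\ell\to\infty$. A cascade at a given rate is also a cascade at any smaller rate. Intersecting $\mathcal V_+$ with its complex conjugate completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm/complete}}

\begin{proof}
Choose $\gamma$ so that $(k,\gamma)$ is admissible. Since $\Psi(x)\to1$ as $x\to+\infty$, we may fix $a$ so negative that $\Psi(x-a)\ge1-\frac\eps4$ on $[0,1]$.

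Let $f_N=e^{iNx}b(x)$. Then $M(f_N)=1$, and $\cB_a(f_N)$ does not depend on $N$. As $N\to\infty$,
\begin{equation*}
 \Gamma_a(f_N)\ge\big(1-\tfrac\eps4\big)N-O(1)\qtq{and}E(f_N)\le N+O(1),
\end{equation*}
where the second bound uses $\omega(\xi)\le1+|\xi|$. Since $(1-\frac\eps4)^2>1-\eps$, the inequality
\begin{equation*}
 \Gamma_a(f)>\sqrt{(1-\eps)E(f)}\,\Big(\sqrt{E(f)}+\sqrt{M(f)}\Big)
\end{equation*}
holds for $f=f_N$ once $N$ is large. This inequality therefore defines a nonempty open subset of $H^{s,k}$. For data in this set, we apply Proposition~\ref{criterion} with $\ell=k$ and with $\Gamma$ equal to the right side.
\end{proof}

\subsection{Brief remark on the endpoint cases}\label{remark}
Two natural cases lie just outside our argument, and we make no claim about them.

The first is \eqref{SR} with $p=3$. Here $q=\gamma=1$, so $\vartheta>1$ for every $k$ and the integral in \eqref{loss} diverges. Even in the limit $k\to\infty$, our bound allows a fixed amount of momentum to be lost each time the mass at the front is halved.

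The second is the half-wave equation, the infinite-depth limit of \eqref{FD}. Its symbol $|\xi|$ is not analytic at the origin, and the commutator in Lemma~\ref{commutator} then has no sign. As a result, our argument does not prevent mass from leaking ahead of the light cone through very low frequencies.

We also do not know whether the rates $\beta_k$ are optimal, or whether the cascading data for \eqref{SR} remain dense when $s\ge\frac1{p-1}$.

\end{document}
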